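\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\Cen}{\mathrm{C}}
\newcommand{\Zen}{\mathrm{Z}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\fix}{fix}
\begin{document}

\title{Generators and commutators in finite groups;\\ a short proof with linear bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Suppose that $y_1,\ldots,y_r$ generate a group $G$ and that $H$ is a normal subgroup. Write $[H,y]$ for the set of commutators $[x,y]$ with $x\in H$. When $H$ is \emph{abelian}, each map $x\mapsto[x,y_i]$ is an endomorphism of $H$, and it follows at once that
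\[
[H,G]=[H,y_1]\cdots[H,y_r].
\]
Nikolov and Segal \cite{NS2} proved that for \emph{finite} $G$ a formula of this kind holds for every $H$, once the right-hand side is repeated a bounded number of times. Their main theorem goes further, and allows the $y_i$ to generate only certain quotients of $G$. Among its consequences are the openness of finite-index subgroups in finitely generated profinite groups, first proved in \cite{NS1}, and the finiteness of finitely generated abstract quotients of compact groups.

The argument of \cite{NS2} is long, and it imports several substantial propositions from \cite{NS1}. It is surveyed in \cite{N} and \cite{K} and adapted in \cite{NS3}; we know of no other. Here we give a short proof, which quotes no result from these papers. It uses no structure theory of groups of Lie type, and the bound it gives in the main theorem is best possible up to a constant factor.

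\subsection{Main results}

From now on all groups are finite, and `simple' means `non-abelian simple'. We write $G_0$ for the intersection of the centralizers in $G$ of the simple chief factors of $G$, with $G_0=G$ if there are none. For a subset $X$ of $G$, the set of products of $f$ elements of $X$ is $X^{\ast f}$.

The three theorems below carry the same numbers as their counterparts in \cite{NS2}. In each of them $G$ can be generated by $d\geq1$ elements, and the implied constants are absolute.

\subsubsection{Generators}

\begin{theorem}\label{A}
Assume that $G=K\gen{y_1,\ldots,y_r}=G'\gen{y_1,\ldots,y_r}$, where $K\vartriangleleft G$ and $K\leq G_0$. Then for suitable $x_{ij}\in K$ we have
\[
G=\gen{y_i^{x_{ij}}\mid 1\leq i\leq r,\ 1\leq j\leq f_0},\qquad f_0=O(d).
\]
\end{theorem}

\subsubsection{Commutators}

\begin{theorem}\label{B}
Assume that $\{y_1,\ldots,y_r\}$ generates $G$ and is closed under inversion. Then every $H\vartriangleleft G$ satisfies
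\[
[H,G]=\Bigl(\prod_{i=1}^r[H,y_i]\Bigr)^{\ast f_1},\qquad f_1=O(r).
\]
\end{theorem}

The main theorem is

\begin{theorem}\label{C}
Assume that $G=H\gen{y_1,\ldots,y_r}=G'\gen{y_1,\ldots,y_r}$, where $H\vartriangleleft G$ and $H\leq G_0$. Then
\[
[H,G]=\Bigl(\prod_{i=1}^r[H,y_i]\Bigr)^{\ast f_2},\qquad f_2=O(d).
\]
\end{theorem}

The bounds stated in \cite{NS2} are $f_0=O(rd^2)$, $f_1=O(r^2d)$ and $f_2=O(r^6d^6)$, and there Theorem \ref{C} also requires $\{y_1,\ldots,y_r\}$ to be closed under inversion.

Linear growth of $f_0$ and $f_2$ is unavoidable. Let $H$ be free of rank $d-1\geq1$ among groups of class at most $2$ and exponent $3$, let $y$ be the automorphism inverting the free generators, and put $G=H\rtimes\gen{y}$. Then $G_0=G$ and $H=[H,G]=G'$. It takes $d$ conjugates of $y$ to generate $G/H'$, so $f_0\geq d$. Also $|[H,y]|=3^{d-1}$ and $|H|=3^{d(d-1)/2}$, so $f_2\geq d/2$.

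\subsection{Overview, sources, conventions}

We keep the inductive scheme of Segal \cite{Se} and Nikolov--Segal \cite{NS1}, \cite{NS2}. An equation in conjugates of the $y_i$ is solved modulo a small normal subgroup $N$, by elements that generate $G$ modulo $N$. One then conjugates each of them by an element of $N$, so as to solve the equation exactly and to generate $G$.

The difficulty is to understand the product of these conjugates. In \cite{NS2} this requires an analysis of quadratic maps (\cite{NS1}, \S\S6--7), a theorem on twisted commutators proved separately for inner, diagonal and field automorphisms (\cite{NS2}, \S4.1), an elimination procedure for equations in semisimple groups (\cite{NS2}, \S4.2 and \cite{NS1}, \S8), and the `Gowers trick'.

We replace all of these by one calculation, given in Section \ref{chars}. Choose the conjugating elements at random and take the Fourier transform on $N$. \emph{Because the given elements generate $G$ modulo $N$, only the $G$-invariant characters of $N$ contribute.} There are few of these, and their contributions are easy to estimate. So the product is nearly uniformly distributed in its coset of $N$, and the pigeonhole principle completes the inductive step.

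The closest precedent we know for the calculation is Turaev's count of the lifts of a homomorphism from a surface group \cite{T}, which extends the formula of Frobenius and likewise involves only the invariant characters of the kernel. Garion and Shalev \cite{GaSh} used Proposition \ref{zeta} below to prove that commutators in simple groups are almost equidistributed.

Section \ref{gens} deals with generation. It follows the outline of \cite{NS2}, \S2 and \cite{NS1}, \S5, with two economies: an inequality for ranks of matrices replaces the O'Nan--Scott case analysis in the fixed-point theorem, and chief factors with two simple factors no longer have to be split off. Section \ref{comms} contains the induction and the proofs of the three theorems.

\subsubsection{Facts about simple groups}

Theorems \ref{A} and \ref{C} depend on the classification of finite simple groups only through the following two counting results.

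\begin{proposition}\label{zeta}
\emph{(Liebeck and Shalev \cite{LiSh2}, Theorem 1.1)} There is an absolute constant $c_1\geq1$ such that $\sum_{\psi\in\Irr(S)}\psi(1)^{-2}\leq c_1$ for every quasisimple group $S$.
\end{proposition}

\noindent(They show that the sum tends to $1$ as $|S|\to\infty$.)

\begin{proposition}\label{pyber}
\emph{(Pyber; see \cite{Lu}, Theorem 1.3)} There is an absolute constant $c_2\geq1$ such that, for each $\nu\geq2$, a finite group has at most $\nu^{c_2}$ core-free maximal subgroups of index $\nu$.
\end{proposition}

Let $\kappa(S)$ be the number of conjugacy classes of a simple group $S$. Proposition \ref{zeta} and the Cauchy--Schwarz inequality give $\kappa(S)^2\leq c_1\sum\psi(1)^2=c_1|S|$. Thus $\kappa(S)\leq|S|^{3/4}$ with finitely many exceptions, and $\kappa(S)<|S|$ always. Hence there is an absolute constant $\eta\in(0,\frac12]$ with
\begin{equation}\label{classes}
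\kappa(S)\leq|S|^{1-2\eta}.
\end{equation}

For Theorem \ref{B} alone we also need the Schreier conjecture (the outer automorphism group of a simple group is soluble; \cite{GLS}, \S7.1), and

\begin{proposition}\label{normalsets}
\emph{(Liebeck and Shalev \cite{LiSh1}, Theorem 1.1)} There is an absolute constant $c_3\in\mathbb{N}$ such that $S=C^{\ast c_3r}$ whenever $S$ is a simple group, $r\in\mathbb{N}$, and $C$ is a union of conjugacy classes of $S$ with $|C|^r\geq|S|$.
\end{proposition}

Two elementary facts will be used as well. A perfect group which modulo its centre is a direct product of simple groups is the central product of corresponding quasisimple normal subgroups (\cite{As}, \S31). A subgroup of a direct product of simple groups which projects onto every factor is a direct product of full diagonal subgroups, one for each part of some partition of the factors (\emph{Scott's lemma}, \cite{Sc}, p.~328).

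\subsubsection{Notation}\label{notation}

We write $x^g=g^{-1}xg$ and $[x,g]=x^{-1}x^g$. For $H\vartriangleleft G$, the last term of the series $H\geq[H,G]\geq[H,G,G]\geq\cdots$ is $[H,_\omega G]$. For tuples in the Cartesian power $G^{(m)}$ put
\[
\bg^{\ba}=(g_1^{a_1},\ldots,g_m^{a_m}),\qquad \pi(\bg)=g_1\cdots g_m,\qquad \gen{\bg}=\gen{g_1,\ldots,g_m}.
\]
Random elements are uniformly distributed; $\mathbb{P}$ and $\mathbb{E}$ denote probability and expectation.

Throughout, $G$ can be generated by $d\geq 1$ elements and $Y=(y_1,\ldots,y_r)$ is a family in $G$, possibly with repetitions, such that
\begin{equation}\label{star}
G=G'\gen{Y}=G_0\gen{Y}.\tag{$\ast$}
\end{equation}
This holds in each of the three theorems.

\medskip\noindent\textbf{Definition.} A \emph{$(Y,k)$-tuple} is a tuple $\bg\in G^{(m)}$, where $m=kr$, such that $g_j$ is conjugate in $G$ to $y_i$ whenever $j\equiv i\pmod r$.

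\medskip\noindent\emph{Remarks.} (i) The image of $G_0$ in a quotient $\overline{G}$ lies in $(\overline{G})_0$. So (\ref{star}) passes to quotients, as does the property of lying in $G_0$.

(ii) A maximal normal subgroup of $G$ contains $G'$ or $G_0$. So no proper normal subgroup contains $Y$.

(iii) A non-abelian chief factor of $G$ inside $G_0$ is not centralized by $G_0$, so it has at least two simple factors.

(iv) A soluble normal subgroup centralizes every non-abelian chief factor, so it lies in $G_0$.

\section{Generators}\label{gens}

\subsection{Fixed points}

If $g$ acts linearly on a finite-dimensional space $V$, let $\rho_V(g)$ be the rank of $g-1$, that is, the codimension of the fixed space of $g$. The function $\rho_V$ is subadditive and invariant under conjugation and inversion, so
\begin{equation}\label{comm}
\rho_V([g,h])\leq2\min\{\rho_V(g),\rho_V(h)\}.
\end{equation}
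For a finite $G$-set $\Omega$ put $\rho_\Omega=\rho_{\mathbb{C}\Omega}$. Thus $|\Omega|-\rho_\Omega(g)$ is the number of cycles of $g$ on $\Omega$, counting fixed points.

The following is a version of \cite{NS2}, Theorem 2.1. Estimating a sum over $Y$, instead of a single term, is what frees $f_0$ and $f_2$ from dependence on $r$.

\begin{theorem}\label{fp}
\emph{(i)} If $\Omega$ is a transitive $G$-set with $|\Omega|\geq2$ then
\[
\sum_{i=1}^r\rho_\Omega(y_i)\geq\tfrac15|\Omega|.
\]
\emph{(ii)} If $V$ is a non-trivial irreducible $\mathbb{F}_pG$-module then
\[
\sum_{i=1}^r\rho_V(y_i)\geq\tfrac15\dim V;\quad\text{equivalently,}\quad\prod_{i=1}^r|V:\Cen_V(y_i)|\geq|V|^{1/5}.
\]
\end{theorem}

Both parts use

\begin{lemma}\label{rank}
Let $V$ be a finite-dimensional space over an algebraically closed field, and let $S\leq\mathrm{GL}(V)$ be perfect and completely reducible. If $y\in\mathrm{GL}(V)$ and $[S,S^y]=1$, then $\rho_V(y)\geq\frac14\dim(V/\Cen_V(S))$.
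\end{lemma}

\begin{proof}
The linear span $A$ of $S$ is a direct sum of full matrix algebras, one for each homogeneous component of $V$. As $S$ is perfect, those belonging to components other than $\Cen_V(S)$ have degree at least $2$. In such an algebra, $ab-ba$ is invertible when $a$ is diagonal with distinct entries and $b$ permutes the basis cyclically. So there exist $a,b\in A$ such that $ab-ba$ has rank $\dim(V/\Cen_V(S))$. Now
\[
u=a-y^{-1}ay=y^{-1}\bigl((y-1)a-a(y-1)\bigr)
\]
has rank at most $2\rho_V(y)$. Since $y^{-1}ay$ commutes with $b$, the matrix $ab-ba=ub-bu$ has rank at most $4\rho_V(y)$.
\end{proof}

Note also that if $V$ is the direct sum of a set $\Delta$ of subspaces permuted transitively by $G$, then
\begin{equation}\label{blocks}
\rho_V(g)/\dim V\geq\rho_\Delta(g)/|\Delta|,
\end{equation}
because a vector fixed by $g$ is determined by one component from each cycle of $g$ on $\Delta$.

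\subsubsection{$G$-sets}

We prove Theorem \ref{fp}(i). By (\ref{blocks}), applied to $\mathbb{C}\Omega$ and a system of maximal blocks, we may assume that $G$ is primitive on $\Omega$. By Remark (i) we may assume that it is faithful.

If $G_0=1$ then $\gen{Y}=G$. The fixed spaces of the $y_i$ on $\mathbb{C}\Omega$ then meet in a line, so $\sum\rho_\Omega(y_i)\geq|\Omega|-1\geq|\Omega|/2$. Otherwise $G_0$ contains a minimal normal subgroup $N$ of $G$, and $N$ is transitive.

\medskip\emph{Case 1: $N$ is abelian}, hence regular. Choose $y\neq1$ in $Y$. If $y$ fixes a point $\omega$, its fixed points are the $\omega x$ with $x\in\Cen_N(y)$, and $\Cen_N(y)$ must be a proper subgroup of $N$. So in any case $y$ moves at least half of the points, and $\rho_\Omega(y)\geq|\Omega|/4$.

\medskip\emph{Case 2: $N$ is non-abelian.} By Remarks (ii) and (iii), some $y\in Y$ moves some simple factor $S$ of $N$, and then $[S,S^y]=1$. Being normal in the transitive group $N$, the group $S$ has no fixed points, so its orbits have length at least $5$. Hence its fixed space in $\mathbb{C}\Omega$ has codimension at least $4|\Omega|/5$, and Lemma \ref{rank} gives $\rho_\Omega(y)\geq|\Omega|/5$.

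\subsubsection{Modules}

We prove Theorem \ref{fp}(ii). Over $\overline{\mathbb{F}}_p$ the module becomes a direct sum of non-trivial irreducible modules, so we may take $V$ to be one of these, and assume that $G$ acts faithfully on it. If $V$ is imprimitive, the result follows from (i) and (\ref{blocks}). So let $V$ be primitive. By Clifford's theorem $V$ is then homogeneous for every normal subgroup of $G$; in particular, abelian normal subgroups consist of scalars.

If $G_0$ is central then $\Cen_V(\gen{Y})$ is a proper submodule for $G=G_0\gen{Y}$. It is therefore zero, and $\sum\rho_V(y_i)\geq\dim V$. Otherwise choose $N\leq G_0$ minimal among the non-central normal subgroups of $G$, and put $Z=N\cap\Zen(G)$. Every normal subgroup of $G$ properly contained in $N$ lies in $Z$. So $N/Z$ is a chief factor, and $\Zen(N)=Z$ because $N$ is not abelian.

\medskip\emph{Case 1: $N/Z$ is abelian} (here we argue as in \cite{GSS} and \cite{NS2}). By Remark (ii) there exist $y\in Y$ and $a\in N$ with $u=[a,y]\neq1$. Either $u\in Z$, or $1\neq[u,b]\in Z$ for some $b\in N$. A non-identity scalar $z$ has $\rho_V(z)=\dim V$, so (\ref{comm}) gives $\rho_V(y)\geq\frac14\dim V$.

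\medskip\emph{Case 2: $N/Z$ is non-abelian.} Then $N'\nleq Z$, so $N$ is perfect and is a central product of quasisimple groups. By Remarks (ii) and (iii), some $y\in Y$ moves one of them, say $S$. As $S$ is subnormal in $G$ it is completely reducible. The $N$-submodule $\Cen_V(S)$ is zero, since otherwise $S$ would act trivially on the homogeneous $N$-module $V$. Lemma \ref{rank} gives $\rho_V(y)\geq\frac14\dim V$.

\medskip This proves Theorem \ref{fp}.

\subsection{Maximal subgroups}

For $M\leq G$ and $g\in G$, let $\fix_M(g)$ be the proportion of right cosets of $M$ fixed by $g$. It depends only on the conjugacy class of $g$. Put $\varepsilon=\eta/5$, with $\eta$ as in (\ref{classes}).

\begin{proposition}\label{max}
Let $N\leq G_0$ be a non-central minimal normal subgroup of $G$, and let $\mathcal{M}_\nu$ be the set of maximal subgroups $M$ of index $\nu$ in $G$ such that $MN=G$. Then

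\emph{(i)} $|\mathcal{M}_\nu|\leq\nu^{d+c_2}$;

\emph{(ii)} $\prod_{i=1}^r\fix_M(y_i)\leq\nu^{-\varepsilon}$ for each $M\in\mathcal{M}_\nu$.
\end{proposition}

\begin{proof}
For $M\in\mathcal{M}_\nu$ put $D=M\cap N$, so that $\nu=|N:D|$. If $N$ is abelian then $D\vartriangleleft G$, so $D=1$.

(i) If $D=1$ then $M$ is generated by lifts of $d$ fixed generators of $G/N$, which leaves at most $|N|^d=\nu^d$ possibilities. If $D\neq1$ then $D$ is not normal in $G$, so $M=\mathrm{N}_G(D)\geq\Cen_G(N)$. The core of $M$ meets $N$ trivially, and so equals $\Cen_G(N)$. Proposition \ref{pyber}, applied to $G/\Cen_G(N)$, allows at most $\nu^{c_2}$ such $M$. Finally $\nu^d+\nu^{c_2}\leq\nu^{d+c_2}$.

(ii) As $N$ is transitive on the cosets of $M$, for random $a\in N$ we have
\begin{equation}\label{fixprob}
\fix_M(g)=\mathbb{P}(g^a\in M).
\end{equation}
We shall bound $\fix_M(g)$ by class functions of $g$. In doing so we may assume that $g\in M$, since $\fix_M(g)=0$ unless $M$ contains a conjugate of $g$. Then
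\[
\fix_M(g)=\mathbb{P}([a,g]\in D).
\]
For abelian $N$ this gives $\fix_M(g)\leq|N:\Cen_N(g)|^{-1}$, and Theorem \ref{fp}(ii) finishes the proof.

Now let $N=S_1\times\cdots\times S_n$, where the $S_j$ are copies of a simple group $S$ and $n\geq2$. Suppose that these factors are grouped into subproducts forming a set $\Omega=\{N_1,\ldots,N_t\}$ permuted by $G$. On a cycle $(N_1,\ldots,N_l)$ of $g$, the components of $[a,g]$ in $N_2,\ldots,N_l$ are $a_j^{-1}a_{j-1}^g$ ($2\leq j\leq l$), and for fixed $a_1$ they depend bijectively on $a_2,\ldots,a_l$. Taking all the cycles together, we see that
\begin{equation}\label{uniform}
\text{some $\rho_\Omega(g)$ of the $t$ components of $[a,g]$ are independent and uniform.}
\end{equation}

The group $M$ permutes the $S_j$ transitively, and with them the projections $R_j\leq S_j$ of $D$. If these are proper subgroups, then $R=R_1\times\cdots\times R_n$ is normalized by $M$ and $MR\cap N=R<N$; so $R\leq M$ by maximality, and $D=R$. If they are not, Scott's lemma applies to $D$. One of the following two cases therefore arises.

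\medskip\emph{Case 1: $D=D_1\times\cdots\times D_t$ with $D_j\leq N_j$, for some $\Omega$ as above with $t\geq2$.} The $D_j$ are conjugate under $M$, so $|N_j:D_j|=\nu^{1/t}$. By (\ref{uniform}), $\fix_M(g)\leq\nu^{-\rho_\Omega(g)/t}$, and Theorem \ref{fp}(i) gives $\prod\fix_M(y_i)\leq\nu^{-1/5}$.

\medskip\emph{Case 2: $D$ is a full diagonal subgroup of $N$.} Take $\Omega=\{S_1,\ldots,S_n\}$. Since $\nu\leq|S|^n$, it suffices by Theorem \ref{fp}(i) to show that
\begin{equation}\label{diag}
\fix_M(g)\leq|S|^{-\eta\rho_\Omega(g)}.
\end{equation}
This is trivial if $\rho_\Omega(g)=0$. As $|D|=|S|$, (\ref{uniform}) gives $\fix_M(g)\leq|S|^{1-\rho_\Omega(g)}$, which is enough if $\rho_\Omega(g)\geq2$.

There remains the case where $g$ acts on $\Omega$ as a transposition, say $(S_1,S_2)$. Identify the $S_j$ with $S$ so that $D=\{(s,\ldots,s)\mid s\in S\}$, and let $\alpha$ be the automorphism of $S$ given by the action of $g$ on $D$. Then $a^g=(a_2^\alpha,a_1^\alpha,\ldots)$. So $[a,g]\in D$ implies $a_1^{-1}a_2^\alpha=a_2^{-1}a_1^\alpha$, which says that the random element $a_1a_2^{-1}$ lies in
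\[
I=\{u\in S\mid u^\alpha=u^{-1}\}.
\]
We estimate $|I|$ by the method of Brauer and Fowler \cite{BF}. If $w=uv$ with $u,v\in I$ then $w^\alpha=(w^{-1})^u$, so each $w\in S$ has at most $|\Cen_S(w)|$ such factorizations. Hence $|I|^2\leq\sum_w|\Cen_S(w)|=\kappa(S)|S|$. By (\ref{classes}) we get $|I|/|S|\leq|S|^{-\eta}$, proving (\ref{diag}).
\end{proof}

\subsection{Lifting generators}

As in \cite{NS1}, a normal subgroup $N$ of $G$ is called \emph{quasi-minimal} if it is minimal among the normal subgroups satisfying $1\neq N=[N,G]$. We recall the basic properties, with their proof.

\begin{lemma}\label{qm}
Let $N$ be quasi-minimal, and let $Z$ be its intersection with the hypercentre of $G$.

\emph{(i)} $N/Z$ is a non-central chief factor of $G$, and $Z\leq\Zen(N)$.

\emph{(ii)} If $N/Z$ is non-abelian then $N$ is a central product of quasisimple groups, permuted transitively by $G$.

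\emph{(iii)} If $K\leq G$ and $KZ=G$ then $K=G$.
\end{lemma}

\begin{proof}
Since $1\neq N=[N,G]$ we have $Z<N$. If $A<N$ is normal in $G$ then $[A,_\omega G]=1$ by minimality, so $A\leq Z$. Hence $N/Z$ is a chief factor, and it is non-central because $N=[N,G]$. The $j$th centre of $G$ commutes with the $j$th term of the lower central series, which contains $N$; so $[Z,N]=1$. In (ii) we have $N'\nleq Z$, so $N$ is perfect, and the claim follows from (i). In (iii), $K\cap N$ is normal in $KZ=G$ and $N=(K\cap N)Z$. Thus $K\cap N\nleq Z$, whence $K\geq N$ and $K=G$.
\end{proof}

\begin{proposition}\label{lift}
Let $N\leq G_0$ be quasi-minimal and let $\bg$ be a $(Y,k)$-tuple with $G=N\gen{\bg}$. If $k\geq(d+c_2+3)/\varepsilon$ then, for random $\ba\in N^{(m)}$,
\[
\mathbb{P}\bigl(\gen{\bg^{\ba}}=G\bigr)\geq\tfrac34.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{qm} we may factor out $Z$, and assume that $N$ is a non-central minimal normal subgroup. If $\gen{\bg^{\ba}}\neq G$ then all the $g_j^{a_j}$ lie in some maximal subgroup $M$, and $MN=G$. For a given $M$ this has probability $\prod_i\fix_M(y_i)^k$, by (\ref{fixprob}). So by Proposition \ref{max} the probability of failure is at most
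\[
\sum_{\nu\geq2}\nu^{d+c_2-\varepsilon k}\leq\sum_{\nu\geq2}\nu^{-3}<\tfrac14.
\]
\end{proof}

\section{Commutators}\label{comms}

For $A\vartriangleleft G$ we write
\[
X(A)=[A,y_1]\cdots[A,y_r].
\]
This set contains $1$ and is contained in $[A,G]$.

\subsection{Two elementary lemmas}

The first lemma is the familiar argument for nilpotent groups (cf.\ \cite{NS1}, Lemma 2.4).

\begin{lemma}\label{nilp}
Let $H\vartriangleleft G$ and $L=[H,_\omega G]$. Then $[H,G]=L\cdot X(H)$. If $G=H\gen{Y}$ then $G=L\gen{Y}$.
\end{lemma}

\begin{proof}
Put $H_1=H$ and $H_{j+1}=[H_j,G]$. Suppose that $[H,G]=H_{j+1}X(H)$, as is true for $j=1$, and work modulo $H_{j+2}$. Then $H_{j+1}$ is central, so the commutator map $H_j\times G\to H_{j+1}$ is a homomorphism in each variable. Since $G=G'\gen{Y}$, every $z\in H_{j+1}$ has the form $\prod[u_i,y_i]$ with $u_i\in H_j$, and for $a_i\in H$ we have $z\prod[a_i,y_i]=\prod[u_ia_i,y_i]$. Hence $[H,G]=H_{j+2}X(H)$, and the first claim follows by induction.

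If $G=H_j\gen{Y}$ then $G'\leq H_{j+1}\gen{Y}$, so $G=G'\gen{Y}=H_{j+1}\gen{Y}$. This gives the second claim.
\end{proof}

The second lemma translates between products of conjugates and products of commutators. For $\bg\in G^{(m)}$ put $q_0=1$ and $q_j=g_1\cdots g_j$, and define $\bg^\ast\in G^{(m)}$ by
\[
g_j^\ast=q_{j-1}q_j^{-1}=q_{j-1}g_j^{-1}q_{j-1}^{-1}.
\]

\begin{lemma}\label{dual}
We have $\gen{\bg^\ast}=\gen{\bg}$ and $\bg^{\ast\ast}=\bg$. For $\ba\in G^{(m)}$,
\[
\pi(\bg^{\ba})=\prod_{j=1}^m[b_j,g_j^\ast]\cdot\pi(\bg),\qquad\text{where }b_j=q_{j-1}a_jq_{j-1}^{-1}.
\]
\end{lemma}

\begin{proof}
The first two claims follow from $g_1^\ast\cdots g_j^\ast=q_j^{-1}$. For the third, note that $[b_j,g_j^\ast]=q_{j-1}g_j^{a_j}q_j^{-1}$, so the product telescopes.
\end{proof}

\subsection{The Key Theorem}

From now on $k=k(d)$ is the least integer exceeding both
\[
(d+c_2+3)/\varepsilon\qquad\text{and}\qquad5(2d+3+\log_2c_1).
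\]
Thus $k=O(d)$; as before $m=kr$. The next statement plays the part of the `Key Theorem' of \cite{NS2}.

\begin{theorem}\label{key}
Let $L=[L,G]\leq G_0$ be a normal subgroup of $G$, and let $\bg,\bh$ be $(Y,k)$-tuples with $G=L\gen{\bg}=L\gen{\bh}$. For each $w\in L\pi(\bg)\pi(\bh)$ there exist $\ba,\bb\in L^{(m)}$ such that
\[
w=\pi(\bg^{\ba})\pi(\bh^{\bb})\qquad\text{and}\qquad\gen{\bg^{\ba}}=\gen{\bh^{\bb}}=G.
\]
\end{theorem}

We draw the consequences first.

\begin{corollary}\label{cor}
If $L=[L,G]\leq G_0$ is normal in $G$ and $G=L\gen{Y}$, then $L=X(L)^{\ast2k}$.
\end{corollary}

\begin{proof}
Let $\by$ be the $m$-tuple consisting of $y_1,\ldots,y_r$ repeated $k$ times, and write the $2m$-tuple $(\by,\by)^\ast$ as $(\bg,\bh)$. Then $\bg=\by^\ast$, and $\bh$ is the conjugate of $\bg$ by $\pi(\by)^{-1}$. So $\bg$ and $\bh$ each generate $\gen{Y}$, and both are $(Y^{-1},k)$-tuples, where $Y^{-1}=(y_1^{-1},\ldots,y_r^{-1})$ again satisfies (\ref{star}). Given $x\in L$, Theorem \ref{key} provides $\ba,\bb\in L^{(m)}$ with
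\[
x\,\pi(\bg)\pi(\bh)=\pi(\bg^{\ba})\pi(\bh^{\bb}).
\]
As $(\bg,\bh)^\ast=(\by,\by)$, Lemma \ref{dual} shows that $x\in X(L)^{\ast2k}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Put $L=[K,_\omega G]$. Then $L=[L,G]\leq G_0$, and $G=L\gen{Y}$ by Lemma \ref{nilp}. Theorem \ref{key} with $\bg=\bh=\by$ gives the result, with $f_0=k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Put $L=[H,_\omega G]$. By Lemma \ref{nilp} and Corollary \ref{cor},
\[
[H,G]=L\cdot X(H)=X(L)^{\ast2k}X(H)\subseteq X(H)^{\ast(2k+1)}\subseteq[H,G].
\]
So we can take $f_2=2k+1$.
\end{proof}

\subsection{Proof of the Key Theorem}

We need one more ingredient, which is proved in Section \ref{chars}.

\begin{proposition}\label{flat}
Let $N\leq G_0$ be quasi-minimal and let $\bg$ be a $(Y,k)$-tuple with $G=N\gen{\bg}$. Then for each $w\in G$ and random $\ba\in N^{(m)}$,
\[
\mathbb{P}\bigl(\pi(\bg^{\ba})=w\bigr)<\frac{3}{2|N|}.
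\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{key}]
We use induction on $|L|$, the case $L=1$ being trivial. Let $L\neq1$ and choose a quasi-minimal normal subgroup $N$ of $G$ inside $L$. The theorem holds for $L/N$ in $G/N$. So after conjugating the entries of $\bg$ and $\bh$ by suitable elements of $L$, we may assume that
\[
G=N\gen{\bg}=N\gen{\bh}\qquad\text{and}\qquad w\in N\pi(\bg)\pi(\bh).
\]
Put
\[
A=\{\pi(\bg^{\ba})\mid\ba\in N^{(m)},\ \gen{\bg^{\ba}}=G\}\subseteq N\pi(\bg),
\]
and define $B\subseteq N\pi(\bh)$ in the same way from $\bh$. Propositions \ref{lift} and \ref{flat} give
\[
\frac34\leq\mathbb{P}\bigl(\pi(\bg^{\ba})\in A\bigr)<\frac{3|A|}{2|N|}.
\]
So $|A|>|N|/2$, and likewise $|B|>|N|/2$. The subsets $A$ and $wB^{-1}$ of the coset $N\pi(\bg)$ must therefore meet. Thus $w\in AB$, as required.
\end{proof}

\subsection{Simple chief factors}

To obtain Theorem \ref{B} we must deal with the part of $H$ lying outside $G_0$. The method is that of \cite{NS2}, \S3.1. In this subsection $Y$ generates $G$ and is closed under inversion, and we take $d=r$.

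\begin{lemma}\label{qs}
There is an absolute constant $c_4$ such that $T=X(T)^{\ast c_4r}$ for every quasisimple normal subgroup $T$ of $G$.
\end{lemma}

\begin{proof}
Put $S=T/\Zen(T)$. The subgroups $\Cen_S(y_i)$ have trivial intersection, so $|[S,y]|=|S:\Cen_S(y)|\geq|S|^{1/r}$ for some $y\in Y$. Let $C=\{[a,y]^b\mid a,b\in T\}$. The identities
\[
[a,y]^b=[ab,y][b^y,y^{-1}],\qquad[a,y]^{-1}=[a^{-1},y]^a
\]
show that $C\subseteq X(T)^{\ast2}$ and $C=C^{-1}$. By Proposition \ref{normalsets}, $T=C^{\ast c_3r}\Zen(T)$. Hence every commutator in $T$ has the form $u^{-1}u^v$ with $u\in C^{\ast c_3r}$ and $v\in T$, and so lies in $X(T)^{\ast4c_3r}$.

Fix an integer $t>2+\frac12\log_2c_1$. By Frobenius's formula, the number of ways to write $w\in T$ as a product of $t$ commutators is
\[
|T|^{2t-1}\sum_{\psi\in\Irr(T)}\frac{\psi(w)}{\psi(1)^{2t-1}}\geq|T|^{2t-1}(1-c_12^{4-2t})>0;
\]
here we use Proposition \ref{zeta}, and the fact that $\psi(1)\geq2$ for $\psi\neq1$. So $c_4=4c_3t$ will do.
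\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $L=[H,_\omega G]$, let $P$ be the last term of the derived series of $L$, and put $Q=P\cap G_0$ and $R=[Q,P]$. Write $X=X(H)$.

Lemma \ref{nilp} gives $[H,G]=LX$. Since $L/P$ is soluble, Remark (iv) lets us apply Corollary \ref{cor} in $G/P$, so $L\subseteq PX^{\ast2k}$. Since $P$ is perfect, the three subgroups lemma gives $R=[R,P]$. Thus $R=[R,G]\leq G_0$, and $R\subseteq X^{\ast2k}$ by Corollary \ref{cor}.

It remains to consider $P/R$. Let $S$ be a simple chief factor of $G$. The image of $P$ in $\mathrm{Aut}(S)$ is perfect and is normalized by $\mathrm{Inn}(S)$, so by the Schreier conjecture it is $1$ or $\mathrm{Inn}(S)$. As $Q$ is the intersection of the subgroups $\Cen_P(S)\vartriangleleft G$, it follows that $P/Q$ is a direct product of simple groups, each normal in $G/Q$. Its perfect central extension $P/R$ is therefore a central product of quasisimple normal subgroups of $G/R$. These commute with one another, so we may apply Lemma \ref{qs} to all of them simultaneously, obtaining $P\subseteq RX^{\ast c_4r}$.

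Altogether $[H,G]=X^{\ast f_1}$ with $f_1=4k(r)+c_4r+1=O(r)$.
\end{proof}

\section{Invariant characters}\label{chars}

It remains to prove Proposition \ref{flat}.

Let $N\vartriangleleft G$, and let $\mathcal{I}$ be the set of non-trivial $G$-invariant irreducible characters of $N$. Suppose that $\theta\in\mathcal{I}$ is afforded by the unitary representation $\Theta$. For each $g\in G$ there is a unitary matrix $U_g$, unique up to a scalar factor, such that
\[
\Theta(a^g)=U_g^{-1}\Theta(a)U_g\qquad(a\in N).
\]
Put
\[
\tau_\theta(g)=|\tr U_g|/\theta(1).
\]
Since $g\mapsto U_g$ is a projective representation, $\tau_\theta(g)$ is unchanged when $g$ is replaced by a conjugate or by its inverse.

\subsection{A Frobenius inequality}

\begin{lemma}\label{frob}
Suppose that $G=N\gen{h_1,\ldots,h_m}$. Then for $x\in N$ and random $\bb\in N^{(m)}$,
\[
\mathbb{P}\Bigl(\prod_{j=1}^m[b_j,h_j]=x\Bigr)\leq\frac1{|N|}\Bigl(1+\sum_{\theta\in\mathcal{I}}\theta(1)^2\prod_{j=1}^m\tau_\theta(h_j)\Bigr).
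\]
\end{lemma}

\begin{proof}
For $\theta\in\Irr(N)$ afforded by a unitary representation $\Theta$, and $h\in G$, put $E_\theta(h)=\mathbb{E}_{b\in N}\,\Theta(b^{-1}b^h)$. The regular character of $N$ is $\sum\theta(1)\theta$ and the $b_j$ are independent, so the probability in question equals
\[
\frac1{|N|}\sum_{\theta\in\Irr(N)}\theta(1)\tr\bigl(E_\theta(h_1)\cdots E_\theta(h_m)\Theta(x^{-1})\bigr).
\]
The trivial character contributes $1$ to the sum.

Replacing $b$ by $ba$ in the definition shows that $\Theta(a)E_\theta(h)=E_\theta(h)\Theta(a^h)$ for all $a\in N$. By Schur's lemma, $E_\theta(h)=0$ unless $h$ fixes $\theta$. As the $h_j$ generate $G$ modulo $N$, a non-trivial $\theta$ can contribute only if $\theta\in\mathcal{I}$. In that case, by Schur's lemma again,
\[
E_\theta(h)=\mathbb{E}_{b\in N}\bigl(\Theta(b)^{-1}U_h^{-1}\Theta(b)\bigr)\,U_h=\frac{\tr U_h^{-1}}{\theta(1)}\,U_h,
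\]
which is $\tau_\theta(h)$ times a unitary matrix. The trace of a unitary matrix of degree $\theta(1)$ has absolute value at most $\theta(1)$, and the lemma follows.
\end{proof}

\subsection{Characters of quasi-minimal subgroups}

\begin{lemma}\label{est}
Let $N\leq G_0$ be quasi-minimal. Then each $\theta\in\mathcal{I}$ satisfies $\theta(1)\geq2$ and
\begin{equation}\label{small}
\prod_{i=1}^r\tau_\theta(y_i)\leq\theta(1)^{-1/5}.
\end{equation}
Moreover
\begin{equation}\label{few}
\sum_{\theta\in\mathcal{I}}\theta(1)^{-2d}\leq c_1.
\end{equation}
\end{lemma}

A $G$-invariant linear character is trivial on $[N,G]=N$, which gives the first assertion. For the others, take $Z$ as in Lemma \ref{qm} and distinguish two cases.

\subsubsection{The soluble case}

Suppose that $V=N/Z$ is abelian, and let $\theta\in\mathcal{I}$. The trace estimate that follows is familiar from the theory of Weil representations (\cite{Ho}, \cite{Is}).

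The central subgroup $Z$ acts in $\Theta$ through a $G$-invariant linear character $\lambda$, and $(u,v)\mapsto\lambda([u,v])$ induces a $G$-invariant bimultiplicative form on $V$. This form is non-trivial because $\theta(1)>1$, hence non-degenerate because $V$ is irreducible. Since $\theta(u)=\theta(u^v)=\lambda([u,v])\theta(u)$ for $u,v\in N$, the character $\theta$ vanishes outside $Z$. It follows that $\theta$ is determined by $\lambda$, and that $\theta(1)^2=|V|$.

As $u$ runs over a transversal to $Z$ in $N$, the matrices $\Theta(u)$ span the full matrix algebra of degree $\theta(1)$, so they form a basis of it. Conjugation by $U_g$ is a linear map on this algebra with trace $|\tr U_g|^2$. Up to roots of unity, it permutes the basis just as $g$ permutes $V$. Hence $|\tr U_g|^2\leq|\Cen_V(g)|$, that is,
\[
\tau_\theta(g)\leq|V:\Cen_V(g)|^{-1/2}.
\]
By Theorem \ref{fp}(ii), $\prod\tau_\theta(y_i)\leq|V|^{-1/10}$, which is (\ref{small}).

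Each $\lambda$ is trivial on $[Z,G]$, so $|\mathcal{I}|\leq|Z:[Z,G]|$. Thus (\ref{few}) will follow if we show that $|Z:[Z,G]|\leq|V|^d$. For this we factor out $[Z,G]$, making $Z$ central in $G$.

A linear character of the abelian group $N'\leq Z$ is determined by the $G$-invariant form that it induces on $V$. That form is determined by its values $(u_0,v)$, $v\in V$, for one fixed non-identity $u_0\in V$, since the conjugates of $u_0$ generate $V$. These values constitute a character of $V$, so $|N'|\leq|V|$. Next, write $A=N/N'$ additively and let $x_1,\ldots,x_d$ generate $G$. Then $A=[A,G]=\sum_jA(x_j-1)$, and each summand is an image of $V$. So $|N|\leq|V|^{d+1}$ and $|Z|\leq|V|^d$, as required.

\subsubsection{The semisimple case}

Suppose that $N/Z$ is non-abelian. Then $N$ is the central product of a set $\Omega=\{S_1,\ldots,S_n\}$ of quasisimple groups permuted transitively by $G$, and $n\geq2$ by Remark (iii).

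Let $\theta\in\mathcal{I}$. Its module is $W_1\otimes\cdots\otimes W_n$, where $W_j$ is an irreducible unitary $S_j$-module with character $\psi_j$, and $\theta$ restricts on $S_j$ to a multiple of $\psi_j$. By invariance, if $S_j^g=S_l$ then $\psi_l(s^g)=\psi_j(s)$ for $s\in S_j$. Hence $\psi_1$ determines $\theta$, and $\theta(1)=e^n$ where $e=\psi_1(1)$. So (\ref{few}) follows from Proposition \ref{zeta} for $S_1$.

Fix $g\in G$. Whenever $S_j^g=S_l$, choose an isometry $W_j\to W_l$ carrying the action of each $s\in S_j$ to that of $s^g$. We may take $U_g$ to be the tensor product of these $n$ isometries, followed by the appropriate reordering of the factors. Its trace is the product, over the cycles of $g$ on $\Omega$, of the traces of the composite isometries around the cycles. Each of these has absolute value at most $e$, so
\[
\tau_\theta(g)\leq e^{-\rho_\Omega(g)}.
\]
By Theorem \ref{fp}(i), $\prod\tau_\theta(y_i)\leq e^{-n/5}$, which is (\ref{small}). This proves Lemma \ref{est}.

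\subsection{Proof of Proposition \ref{flat}}

We may assume that $x=w\pi(\bg)^{-1}$ lies in $N$, for otherwise the probability is zero. By Lemma \ref{dual}, $\pi(\bg^{\ba})=w$ if and only if $\prod[b_j,g_j^\ast]=x$, where $\ba\mapsto\bb$ is a permutation of $N^{(m)}$. Also $G=N\gen{\bg^\ast}$, and $g_j^\ast$ is conjugate to $g_j^{-1}$. So Lemmas \ref{frob} and \ref{est} give
\[
|N|\cdot\mathbb{P}\bigl(\pi(\bg^{\ba})=w\bigr)\leq1+\sum_{\theta\in\mathcal{I}}\theta(1)^{2-k/5}\leq1+c_12^{2d+2-k/5}<\frac32,
\]
because $k/5>2d+3+\log_2c_1$. This establishes Proposition \ref{flat}, and with it Theorems \ref{A}, \ref{B} and \ref{C}.

\begin{thebibliography}{LiSh2}

\bibitem[As]{As} M. Aschbacher, \emph{Finite group theory}, Cambridge Univ. Press, Cambridge, 1988.

\bibitem[BF]{BF} R. Brauer and K. A. Fowler, On groups of even order, \emph{Annals of Math.} \textbf{62} (1955), 565--583.

\bibitem[GaSh]{GaSh} S. Garion and A. Shalev, Commutator maps, measure preservation, and $T$-systems, \emph{Trans. Amer. Math. Soc.} \textbf{361} (2009), 4631--4651.

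\bibitem[GLS]{GLS} D. Gorenstein, R. Lyons and R. Solomon, \emph{The classification of the finite simple groups, no.~3}, Amer. Math. Soc., Providence, 1998.

\bibitem[GSS]{GSS} D. Gluck, \'A. Seress and A. Shalev, Bases for primitive permutation groups and a conjecture of Babai, \emph{J. Algebra} \textbf{199} (1998), 367--378.

\bibitem[Ho]{Ho} R. Howe, On the character of Weil's representation, \emph{Trans. Amer. Math. Soc.} \textbf{177} (1973), 287--298.

\bibitem[Is]{Is} I. M. Isaacs, Characters of solvable and symplectic groups, \emph{Amer. J. Math.} \textbf{95} (1973), 594--635.

\bibitem[K]{K} B. Klopsch, Abstract quotients of profinite groups, after Nikolov and Segal, arXiv:1601.00343.

\bibitem[LiSh1]{LiSh1} M. W. Liebeck and A. Shalev, Diameters of finite simple groups: sharp bounds and applications, \emph{Annals of Math.} \textbf{154} (2001), 383--406.

\bibitem[LiSh2]{LiSh2} M. W. Liebeck and A. Shalev, Fuchsian groups, finite simple groups and representation varieties, \emph{Invent. Math.} \textbf{159} (2005), 317--367.

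\bibitem[Lu]{Lu} A. Lubotzky, The expected number of random elements to generate a finite group, \emph{J. Algebra} \textbf{257} (2002), 452--459.

\bibitem[N]{N} N. Nikolov, Algebraic properties of profinite groups, arXiv:1108.5130.

\bibitem[NS1]{NS1} N. Nikolov and D. Segal, On finitely generated profinite groups, I: strong completeness and uniform bounds, \emph{Annals of Math.} \textbf{165} (2007), 171--238.

\bibitem[NS2]{NS2} N. Nikolov and D. Segal, Generators and commutators in finite groups; abstract quotients of compact groups, \emph{Invent. Math.} \textbf{190} (2012), 513--602; arXiv:1102.3037.

\bibitem[NS3]{NS3} N. Nikolov and D. Segal, On normal subgroups of compact groups, \emph{J. European Math. Soc.} \textbf{16} (2014), 597--618.

\bibitem[Sc]{Sc} L. L. Scott, Representations in characteristic $p$, \emph{Proc. Sympos. Pure Math.} \textbf{37} (1980), 319--331.

\bibitem[Se]{Se} D. Segal, Closed subgroups of profinite groups, \emph{Proc. London Math. Soc.} \textbf{81} (2000), 29--54.

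\bibitem[T]{T} V. Turaev, On certain enumeration problems in two-dimensional topology, arXiv:0804.1489; Sections of fiber bundles over surfaces, arXiv:0904.2692.

\end{thebibliography}
\end{document}
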